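\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{mth}{Theorem}[section]
\newtheorem{cor}[mth]{Corollary}
\newtheorem{lem}[mth]{Lemma}
\theoremstyle{remark}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wce}{\operatorname{wce}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cond}{\operatorname{cond}}

\begin{document}

\title[Regularity of Fekete points]{The Coulomb gas on the sphere:
Ward's identity and the regularity of Fekete points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n$-point configurations of minimal logarithmic energy on the sphere,
and prove that their potential is bounded uniformly in $n$, apart from its poles.
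The polynomials with these zeros have condition number of the least possible
order $\sqrt n$, the spherical cap $L^2$-discrepancy has the least possible order
$n^{-3/4}$, and the points integrate $H^s$-functions at the optimal rate for
$1<s<5/2$. A variant of the method shows that, at every positive temperature, the
number variance of the spherical Coulomb gas obeys the perimeter law.
\end{abstract}

\maketitle

\section{Introduction and main results}

The minimizers of logarithmic energy on the sphere, or elliptic Fekete points,
are the ground states of a two-dimensional Coulomb gas. They are the subject of
Smale's seventh problem \cite{Sm}, which grew out of the discovery by Shub and
Smale \cite{SS} that they are the zeros of well-conditioned polynomials. The
minimal energy has an expansion up to $o(n)$, see \cite{BS}, but this says little
about how evenly the points are spread. It has long been expected that they are,
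in several precise senses, as regular as a point set can be. In this article we
confirm this for the condition number and for the $L^2$-discrepancy.

Our method shares its use of Ward's identity with the work of Ameur, Kang and Seo \cite{AKS} on the random
normal matrix model. They study the logarithm of the characteristic polynomial at
a point by inserting a charge there. Ward's identity is kept in distributional
form, so that it holds across the singularity, and is then rescaled. As the
identity has many solutions, it is supplemented by a separate proof of rotational
symmetry. We work at zero temperature, where there is no
determinantal structure. The stress tensor takes the place of the correlation
kernel, and the symmetry to be proved is that this tensor is isotropic on average.

\subsubsection*{General notation}
On a round sphere in $\mathbb R^3$, $|x-y|$ is the Euclidean and $d(x,y)$ the
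geodesic distance, $D(x,r)$ is a geodesic disk, $dA$ is area, and $\Delta$ is the
Laplace--Beltrami operator. The gradient of $f$ rotated by a right angle is
$\nabla^\perp f$. Normalized area on the unit sphere $\Sp$ is denoted $\sigma$.
Positive constants $C,c$ never depend on $n$ or on the configuration, and
$a\asymp b$ means $ca\le b\le Ca$.

\subsection{The model}\label{model}
A configuration $X=\{x_j\}_1^n\subset\Sp$, $n\ge2$, is a \textit{Fekete set} if
it maximizes $\prod_{j<k}|x_j-x_k|$. The \textit{Coulomb gas} at inverse
temperature $\beta>0$ is the random configuration with law
\begin{equation}\label{gibbs}
d\bfP=\tfrac1{Z}\prod_{j<k}|x_j-x_k|^\beta\,d\sigma^{\otimes n}.
\end{equation}
To any configuration we associate the function
$$P_X(x)=\prod_{j=1}^n\tfrac{\sqrt e}2\,|x-x_j|,$$
which is normalized so that $\int\log P_X\,d\sigma=0$. We use three standard
measures of regularity.

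The first is the \textit{condition number} of the polynomial whose zeros are the
stereographic images of the $x_j$. By \cite{SS} it is
\begin{equation}\label{cond}
\cond(X)=\tfrac12\sqrt{n(n+1)}\,\max_j
\frac{\big(\int\prod_k|x-x_k|^2\,d\sigma(x)\big)^{1/2}}{\prod_{k\ne j}|x_j-x_k|}.
\end{equation}

The second is the \textit{worst-case error}
$$\wce_s(X)=\sup_{\|f\|_{H^s}\le1}
\Big|\tfrac1n\sum_jf(x_j)-\int f\,d\sigma\Big|,\qquad s>1.$$
Here $\|f\|_{H^s}^2=\sum(1+m)^{2s}|\langle f,Y_{m,i}\rangle|^2$, where the $Y_{m,i}$
are spherical harmonics of degree $m$, orthonormal in $L^2(\sigma)$.

The third is the \textit{$L^2$-discrepancy} $D_2(X)$, defined by
\begin{align*}
\mathcal V(X,\theta)&=\int\big(\#(X\cap D(x,\theta))-n\sigma(D(x,\theta))\big)^2\,d\sigma(x),\\
D_2(X)^2&=n^{-2}\int_0^\pi\mathcal V(X,\theta)\sin\theta\,d\theta.
\end{align*}

Every configuration satisfies $\cond(X)\ge c\sqrt n$, $\wce_s(X)\ge c_sn^{-s/2}$
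and $D_2(X)\ge cn^{-3/4}$; see \cite{BEMO}, \cite{BSSW} and \cite{Be},
respectively.

\subsection{Main results}
Our principal result says that $P_X$ behaves like the weighted modulus of the
Weierstrass sigma function of a lattice.

\begin{mth}\label{mt1}
There is an absolute constant $C$ such that every Fekete set satisfies
$$C^{-1}\sqrt n\,\dist(x,X)\le P_X(x)\le C\sqrt n\,\dist(x,X),\qquad x\in\Sp.$$
\end{mth}

\begin{cor}\label{c1}
Every Fekete set satisfies $\cond(X)\asymp\sqrt n$, and for every $j$,
$$\prod_{k\ne j}|x_j-x_k|\asymp\sqrt n\,(2/\sqrt e)^n.$$
\end{cor}

Shub and Smale proved that $\cond(X)\le\sqrt{n(n+1)}$ for Fekete sets, and we know
of no later improvement of this order. Beltr\'an, Etayo, Marzo and Ortega-Cerd\`a
\cite{BEMO} reached the order $\sqrt n$ with explicitly constructed
configurations, by proving for these an estimate of the kind in
Theorem \ref{mt1}. The boundedness of $P_X$ is a zero temperature phenomenon: for
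the planar gas at positive temperature the maximum of the potential grows like
$\log n$, see \cite{LLZ}.

\begin{mth}\label{mt2}
Every Fekete set satisfies
$$\wce_s(X)\le C_s\,n^{-s/2}\quad(1<s<\tfrac52),\qquad
\mathcal V(X,\theta)\le C\sqrt n\,\sin\theta\quad(0<\theta<\pi).$$
In particular $D_2(X)\asymp n^{-3/4}$.
\end{mth}

Bounds of order $n^{-1/4}$ and $n^{-1/3}$ for the cap discrepancy of Fekete sets
are found in \cite{Br} and \cite{MM}. The best bound known to us, also in the
$L^2$-sense, is $O(n^{-1/2})$, which follows from the work of Lev and
Ortega-Cerd\`a \cite{LO}. Brauchart, Saff, Sloan and Womersley \cite{BSSW}
conjectured on numerical grounds that the rate $n^{-s/2}$ holds for $1<s<3$ (our
Fekete sets are their ``log energy points''). To our knowledge this had not been
proved for any $s$. The case $s=3/2$ is equivalent to optimal $L^2$-discrepancy,
and its relation to $\mathcal V$, i.e., to hyperuniformity, is studied in
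\cite{BGK}.

\begin{rem}
We do not settle the range $5/2\le s<3$ of the conjecture in \cite{BSSW}. Nor do
we improve the bound $O(n^{-1/2})$ for the discrepancy in supremum norm.
\end{rem}

A part of the argument survives at positive temperature.

\begin{mth}\label{mt3}
Let $X$ have the law \eqref{gibbs}, with any $\beta>0$. Then for each cap,
$$\Var\#(X\cap D(x,\theta))\le C_\beta\sqrt n\,\sin\theta.$$
Moreover, $\bfE\wce_s(X)^2\le C_{\beta,s}\,n^{-s}$ for $1<s<2$.
\end{mth}

Thus the variance is at most a constant times the perimeter, measured in units of
the interparticle distance. This is the law predicted for Coulomb systems in
\cite{MY,JLM}. For the determinantal case $\beta=2$, see \cite{AZ,Ber}. For
general $\beta$, Lebl\'e \cite{Le} proved that in the planar gas the variance for
a disk of radius $R$ is $o(R^2)$, with a logarithmic gain. Our proof uses rotation
invariance, and does not apply to a fixed disk in a finite planar system.

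\subsection{Outline of the strategy; a further result}\label{outline}
For bounded $n$ all the statements are elementary, so we assume that $n$ is large.
We dilate $\Sp$ to the sphere $\Sigma$ of area $n$ and radius $L=\sqrt{n/4\pi}$,
and keep the notation $x_j$ for the dilated points. Put
$$G(x,y)=-\tfrac1{2\pi}\log\tfrac{\sqrt e\,|x-y|}{2L},\qquad
U=\sum_jG(\cdot,x_j),\qquad \nu=\sum_j\delta_{x_j}-dA.$$
Then $\int G(\cdot,y)\,dA=0$ and $-\Delta G(\cdot,y)=\delta_y-1/n$. Hence
$-\Delta U=\nu$, and $P_X$ corresponds to $e^{-2\pi U}$. Fekete sets minimize
$H(X)=\sum_{j\ne k}G(x_j,x_k)$. For measures we write
$G\mu=\int G(\cdot,y)\,d\mu(y)$ and $\langle\mu,\mu'\rangle=\int G\mu\,d\mu'$.

\begin{defn}
Given a scale $R$ with $2\le R\le L/100$, a smooth function or tensor field $f$ on
$\Sigma$ has \textit{order $\alpha$} if $|\nabla^kf|\le C_kR^{\alpha-k}$ for all
$k\ge0$. The $C_k$ are regarded as fixed, and other constants may depend on them.
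\end{defn}

If distances are divided by $R$, the sphere has curvature at most $10^{-4}$. The
usual estimates for distance functions and flows at scale $R$ are therefore
uniform in $n$ and $R$. Theorems \ref{mt1} and \ref{mt2} will follow by summing
the next estimate over dyadic scales.

\begin{mth}\label{mt4}
Let $X$ be a Fekete set, $p\in\Sigma$ and $2\le R\le L/100$. If $v$ is a vector
field of order $1$ supported in $D(p,R/10)$, then
$$\Big|\int U\dv v\,dA\Big|\le CR^{3/2}\log R.$$
\end{mth}

The proof has three steps. Removing a charge and inserting it elsewhere gives
bounds on the microscopic scale, and these bound the integral by $CR^3$. Ward's
identity then expresses the integral through a trace-free stress tensor, which
gains almost a factor $R$. Finally, we cut the configuration along a circle and
let the inside slide by an area-preserving flow for time $t$. The cut costs energy
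of order $R$, and the strain costs $t^2R^2$, while a mean shear stress $\tau$
would release $t\tau R^2$. Minimality thus forces $\tau=O(R^{-1/2})$, up to a
logarithm.

The closest earlier work concerns the plane, with a confining potential. Local
energy bounds for minimizers were obtained in \cite{RS,ArS}, and smooth linear
statistics are treated in \cite{BBNY,LS,Se}, the last two including minimizers.
The idea of isolating the stress term by means of a comparatively large
deformation is due to those works. There it rests on an expansion of the free
energy for variable densities, which the sliding argument allows us to avoid. The
smearing of charges and the neutralization of the cut are simple forms of
techniques used in \cite{SaS}. Our use of Lagrange polynomials follows
\cite{AO,LO,A}, and the treatment of close pairs in Section \ref{temp} is a case
of Thoma's isotropic averaging \cite{T}. The proofs below do not depend on results
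from these papers.

\subsection{Plan of the paper}
Section \ref{micro} contains the microscopic estimates, and Section \ref{ward}
Ward's identity. In Section \ref{iso} we prove isotropy and Theorem \ref{mt4}. In
Section \ref{pot} we deduce Theorem \ref{mt1} and its corollary. Section
\ref{temp} treats positive temperature, and in Section \ref{quad} we prove
Theorems \ref{mt2} and \ref{mt3}.

\section{Insertion of a charge and microscopic estimates}\label{micro}

For a configuration of distinct points, put
$$U_j=U-G(\cdot,x_j),\qquad w_j=U_j-U_j(x_j),\qquad
\ell_j(x)=e^{-2\pi w_j(x)}=\prod_{k\ne j}\frac{|x-x_k|}{|x_j-x_k|}.$$
If the charge at $x_j$ is removed and inserted at $x$, then $H$ changes by
$2w_j(x)$. Write $d_j=\min_{k\ne j}d(x_j,x_k)$.

\begin{lem}\label{basic}
For $r\le L$, the mean of $w_j$ over $\partial D(x_j,r)$ is at most
$\frac12r^2-\frac1{2\pi}\log^+(r/d_j)$. Moreover,
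\begin{equation}\label{lagr}
1\le\sum_j\ell_j(x)\,e^{-d(x,x_j)^2/2},\qquad x\in\Sigma.
\end{equation}
\end{lem}

\begin{proof}
We have $w_j(x_j)=0$ and $\Delta w_j=\frac{n-1}n-\sum_{k\ne j}\delta_{x_k}$. With
$D_s=D(x_j,s)$, the derivative of the circular mean at radius $s$ is
$$\big(\tfrac{n-1}n|D_s|-\#\{k\ne j:x_k\in D_s\}\big)\big/|\partial D_s|.$$
For $s\le L$ we have $|D_s|/|\partial D_s|=L\tan(s/2L)\le s$ and
$|\partial D_s|\le2\pi s$. The first claim follows by integration.

By continuity it suffices to prove \eqref{lagr} when $-x\notin X$. Project
stereographically so that $x$ goes to $0$ and $x_j$ to $z_j$. Lagrange
interpolation of the constant $1$ gives $1=\sum_j\prod_{k\ne j}z_k/(z_k-z_j)$. The
$j$-th term has modulus
$$\ell_j(x)(1+|z_j|^2)^{-(n-1)/2}=\ell_j(x)\cos^{n-1}\big(d(x,x_j)/2L\big).$$
Now use that $\cos t\le e^{-t^2/2}$ on $[0,\pi/2]$.
\end{proof}

The first two assertions of the next lemma are well known.

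\begin{lem}\label{mic}
Let $X$ be a Fekete set. Then $d_j\ge e^{-\pi}$ for all $j$, and there is an
absolute constant $b\ge1$ such that $d(x,X)\le b$ for all $x$. We have
$\nabla U_j(x_j)=0$, and
\begin{equation}\label{cell}
|\nabla U_j|+|\nabla^2U_j|\le C\quad\text{on the Voronoi cell of }x_j.
\end{equation}
Consequently $|\nabla U|\le C/d(\cdot,X)$, and the function
$\tilde U=U+\frac1{2\pi}\log d(\cdot,X)$ is Lipschitz with an absolute constant.
\end{lem}

\begin{proof}
Minimality gives $w_j\ge0$, so $\nabla U_j(x_j)=0$ and $\ell_j\le1$. Lemma
\ref{basic} with $r=1$ gives $d_j\ge e^{-\pi}$. By this separation and
\eqref{lagr}, $1\le Ce^{-d(x,X)^2/4}$, which provides $b$.

Let $D=D(x_j,3b)$. Since $w_j\ge0$, Lemma \ref{basic} gives $\int_D|w_j|\,dA\le C$.
Consider
$$f=w_j+\tfrac1{2\pi}\sum_{k\ne j,\ x_k\in D}\log|\cdot-x_k|,$$
where the sum has a bounded number of terms. Then $\int_D|f|\,dA\le C$, and
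$\Delta f$ is a constant in $[0,1]$ on $D$. Interior estimates bound $\nabla f$
and $\nabla^2f$ on $D(x_j,2b)$. The Voronoi cell of $x_j$ lies in this disk, at
distance at least $e^{-\pi}/2$ from the other points. This proves \eqref{cell}.
The last assertions follow by writing $U=U_j+G(\cdot,x_j)$ on each cell.
\end{proof}

\section{Ward's identity at zero temperature}\label{ward}

In this section and the next, $X$, $p$ and $R$ are as in Theorem \ref{mt4}. By
Lemma \ref{mic}, $|\int U\dv v\,dA|=|\int v\cdot\nabla U\,dA|\le CR^3$. We may thus
assume that $R$ exceeds any given constant.

\subsection{The stress tensor}
Put
$$B=D(p,9R),\qquad J=\{j:x_j\in D(p,10R)\},\qquad\eta=R^{-3},$$
and note that $\#J\le CR^2$. Let $\mu_j$ be normalized area measure on
$D(x_j,\eta)$ if $j\in J$, and let $\mu_j=\delta_{x_j}$ otherwise. These measures
have disjoint supports. Define $V=\sum_jG\mu_j$.

For $j\in J$ the function $G\mu_j$ is radial about $x_j$, with gradient at most
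$C/\eta$. Outside $D(x_j,\eta)$ it equals $G(\cdot,x_j)+c_\eta$, where the constant
$c_\eta$ lies in $[0,\eta^2/n]$. Hence $\nabla V=\nabla U$ outside the small disks,
and on $B$,
$$-\Delta V=\sum_{j\in J}\mu_j-1,\qquad|\nabla V|\le C/\max\{\eta,d(\cdot,X)\}.$$
If a set $E\subset B$ is covered by $N$ unit disks, it follows that
\begin{equation}\label{loc}
\int_E|\nabla V|\,dA\le CN,\qquad\int_E|\nabla V|^2\,dA\le CN\log R.
\end{equation}

The \textit{stress tensor} is the symmetric, trace-free tensor
$$T=\nabla V\otimes\nabla V-\tfrac12|\nabla V|^2\,\mathrm{Id}.$$
It satisfies $\dv T=\Delta V\,\nabla V$ in the sense of distributions on $B$.

\subsection{The identity}
As in \cite{AKS}, the test field need not vanish near the singularities.

\begin{lem}\label{wl}
If $v$ is a vector field of order $1$ with compact support in $B$, then
$$\int U\dv v\,dA=\int\langle T,\nabla v\rangle\,dA+O(R).$$
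\end{lem}

\begin{proof}
Integration by parts gives
\begin{equation}\label{ibp}
\int\langle T,\nabla v\rangle\,dA
=\sum_{j\in J}\int v\cdot\nabla V\,d\mu_j-\int v\cdot\nabla V\,dA.
\end{equation}
Replacing $V$ by $U$ in the last integral causes an error $O(\#J\cdot R\eta)=O(1)$,
and $-\int v\cdot\nabla U\,dA=\int U\dv v\,dA$.

On $D(x_j,\eta)$ we have $\nabla V=\nabla U_j+\nabla G\mu_j$, and
$|\nabla U_j|\le C\eta$ by Lemma \ref{mic}. So the terms $\nabla U_j$ contribute
$O(1)$ to the sum in \eqref{ibp}. The field $\nabla G\mu_j$ is radial. At distance
$s$ from $x_j$ along the geodesic with unit direction $e$, the radial component
of $v$ is
$$v(x_j)\cdot e+s\,\nabla_ev(x_j)\cdot e+O(s^2/R).$$
Averaging over $e$, we obtain
$$\int v\cdot\nabla G\mu_j\,d\mu_j=c'\dv v(x_j)+O(\eta/R),$$
where $c'=O(1)$ does not depend on $j$. Finally, by Lemma \ref{mic},
\[\sum_j\dv v(x_j)=\int\dv v\,d\nu=\int\nabla U\cdot\nabla\dv v\,dA=O(R).\qedhere\]
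\end{proof}

\section{A priori isotropy}\label{iso}

Ward's identity also holds for a sheared lattice, so it cannot by itself show that
$T$ is small on average. For this we compare $X$ with distant configurations.

\subsection{Insertion of smeared charges}

\begin{lem}\label{ins}
Let $\mu_j'$, $j\in J$, be probability measures with bounded densities. Suppose
that $\lambda:=\sum_{j\in J}(\mu_j'-\mu_j)=-\dv E$, where the field $E\in L^2$ has
compact support in $B$. Then
$$\sum_{j\in J}\big(\langle\mu_j',\mu_j'\rangle-\langle\mu_j,\mu_j\rangle\big)
\le\int_B\big(|\nabla V+E|^2-|\nabla V|^2\big)\,dA+C.$$
\end{lem}

\begin{proof}
Put $\mu_j'=\mu_j$ for $j\notin J$. Remove all the charges, and insert new ones
independently with laws $\mu_j'$. The expected energy is at least the minimum, so
$$H(X)\le\sum_{j\ne k}\langle\mu_j',\mu_k'\rangle.$$
Expanding, we find that the right-hand side equals
$$\sum_{j\ne k}\langle\mu_j,\mu_k\rangle+2\int V\,d\lambda+\langle\lambda,\lambda\rangle
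-\sum_{j\in J}\big(\langle\mu_j',\mu_j'\rangle-\langle\mu_j,\mu_j\rangle\big).$$
The first sum is $H(X)+2(n-1)c_\eta\#J\le H(X)+C$. Moreover
$\int V\,d\lambda=\int E\cdot\nabla V\,dA$. Finally,
$\langle\lambda,\lambda\rangle=\int|\nabla G\lambda|^2\,dA\le\int|E|^2\,dA$, since
$\nabla G\lambda$ is the orthogonal projection of $E$ onto gradients.
\end{proof}

\subsection{Sliding along a circle}
Fix a point $q$ with $d(p,q)=3R$, and write $\rho=d(\cdot,q)$.

\begin{lem}\label{slip}
Let $R\le r\le5R$, and let $\omega$ be a function of order $1$ supported in
$\{R/2<\rho<6R\}$. Put $g=\omega\cdot(\rho-r)$, $v=\nabla^\perp g$ and
$\Omega=\{\rho<r\}$. Then
$$\Big|\int_\Omega\langle T,\nabla v\rangle\,dA\Big|\le CR^{3/2}\log R.$$
\end{lem}

\begin{proof}
The integral is linear in $\omega$. After adding and subtracting a suitable bump
function, we may assume that $R\le\omega\le KR$ on $\{|\rho-r|\le R/4\}$, for some
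constant $K$.

The field $v$ has order $1$, is divergence free, and is tangent to
$\partial\Omega$. Let $\Phi$ be its flow at time $t$, where $|t|\le1$. Then $\Phi$
preserves area, the function $g$, and the disk $\Omega$. It is uniformly
bi-Lipschitz, $|\nabla d\Phi|\le C/R$, and for tangent vectors $e$,
\begin{equation}\label{strain}
|d\Phi\,e|^2=|e|^2+2t\,\nabla_ev\cdot e+O(t^2)|e|^2.
\end{equation}

\smallskip
\noindent\textit{Step 1: a neutral cut.}
Let $h$ be a large constant, to be fixed shortly, and assume $R\gg h$. Put
$$S=\{|\rho-r|<h\},\qquad S_0=\{|\rho-r|<h/2K\}.$$
Define $\chi=\frac12-\frac g{2hR}$ on $\Lambda=S\cap\{|g|<hR\}$, and
$\chi=\1_\Omega$ elsewhere. Since $|g|\ge hR$ on $\partial S$, the set $\Lambda$ is
invariant under the flow, and so is $\chi$. The function $\chi$ is Lipschitz with
$|\nabla\chi|\le C/h$, and $\frac14\le\chi\le\frac34$ on $S_0$.

Cut $S$ along geodesics issuing from $q$ into $O(R/h)$ cells, each uniformly
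bi-Lipschitz equivalent to a square of side $h$. For such a cell $Z$,
\eqref{loc} gives
$$\Big|\int_Z\nabla\chi\cdot\nabla V\,dA\Big|\le Ch.$$
On the other hand, as $d(\cdot,X)\le b$, there are at least $ch^2$ indices $j$ with
$D(x_j,1)\subset Z\cap S_0$. Here $C$ and $c$ do not depend on $h$. Fix $h$ so
large that we can assign to these indices numbers $\epsilon_j$ with
$|\epsilon_j|\le\frac14$, such that the measure
$$\gamma=\nabla\chi\cdot\nabla V\,dA+\sum_j\epsilon_j\mu_j$$
gives mass zero to every cell. For all other indices we set $\epsilon_j=0$.

For $\varphi\in H^1(Z)$ we claim that
\begin{equation}\label{dual}
\Big|\int_Z\varphi\,d\gamma\Big|\le C\sqrt{\log R}\,\|\nabla\varphi\|_{L^2(Z)}.
\end{equation}
We may assume that $\varphi$ has mean zero. The first part of $\gamma$ is then
handled by \eqref{loc} and Poincar\'e's inequality. For the second part, note that
$\mu_j$ differs from normalized area on $D(x_j,1)$ by the divergence of a radial
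field, supported in that disk and bounded by $C/\max\{\eta,d(\cdot,x_j)\}$. This
proves \eqref{dual}.

By the Riesz representation theorem, applied in each cell, $\gamma=-\dv F_1$ for a
field $F_1$ which vanishes off $S$ and has $\int|F_1|^2\,dA\le CR\log R$. Now put
$$\alpha_j=(\chi+\epsilon_j)\mu_j,\qquad j\in J,$$
so that $0\le\alpha_j\le\mu_j$. Then
$$\sum_{j\in J}\alpha_j-\chi\,dA=-\chi\Delta V\,dA+\sum_j\epsilon_j\mu_j
=-\dv(\chi\nabla V)+\gamma.$$
We have thus obtained
\begin{equation}\label{neutral}
\sum_{j\in J}\alpha_j-\chi\,dA=-\dv F,\qquad F=\1_\Omega\nabla V+F_2,
\end{equation}
where $F_2=F_1+(\chi-\1_\Omega)\nabla V$ vanishes off $S$ and satisfies
$\int|F_2|^2\,dA\le CR\log R$.

\smallskip
\noindent\textit{Step 2: the field energy.}
Define probability measures $\mu_j'=\mu_j-\alpha_j+\Phi_*\alpha_j$, $j\in J$. For a
vector field $F$ write $\Phi_*F=(d\Phi\,F)\circ\Phi^{-1}$. Since $\Phi$ preserves
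area, $\Phi_*$ commutes with the divergence. It also fixes $\chi\,dA$. By
\eqref{neutral}, Lemma \ref{ins} therefore applies with $E=\Phi_*F-F$, and
$$\nabla V+E=\1_{\Omega^c}\nabla V+\Phi_*(\1_\Omega\nabla V)+(\Phi_*F_2-F_2).$$
The first two terms live on the disjoint sets $\Omega^c$ and $\Omega$. The third
lives on a strip of bounded width around $\partial\Omega$. On this strip each of
the three terms has squared $L^2$-norm at most $CR\log R$, by \eqref{loc} and
Step 1. Hence
$$\int_B\big(|\nabla V+E|^2-|\nabla V|^2\big)\,dA
\le\int_\Omega\big(|d\Phi\,\nabla V|^2-|\nabla V|^2\big)\,dA+CR\log R.$$
As $\dv v=0$, we have $\nabla_{\nabla V}v\cdot\nabla V=\langle T,\nabla v\rangle$.
By \eqref{strain} and \eqref{loc}, the right-hand side is thus at most
\begin{equation}\label{field}
2t\int_\Omega\langle T,\nabla v\rangle\,dA+C(t^2R^2+R)\log R.
\end{equation}

\smallskip
\noindent\textit{Step 3: the self-energies.}
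If $D(x_j,\eta)$ lies outside $\Omega\cup S$, then $\mu_j'=\mu_j$.

If it lies in $\Omega\setminus S$, then $\mu_j'=\Phi_*\mu_j$, and
$$\langle\mu_j',\mu_j'\rangle-\langle\mu_j,\mu_j\rangle
=-\frac1{2\pi}\iint\log\frac{|\Phi x-\Phi y|}{|x-y|}\,d\mu_j(x)\,d\mu_j(y).$$
Let $e$ be the unit direction of $x-y$ in normal coordinates at $x_j$. The quotient
is $|d\Phi(x_j)e|+O(\eta)$, so by \eqref{strain} its logarithm is
$t\,\nabla_ev(x_j)\cdot e+O(t^2+\eta)$. The direction $e$ is uniformly distributed
and $\dv v=0$, so the linear term averages to zero. These indices contribute
$O(t^2R^2+1)$ in total.

There remain $O(R)$ indices, for which $D(x_j,\eta)$ meets $S$. For these $\mu_j'$
is supported in $B$, so
$$\langle\mu_j',\mu_j'\rangle\ge\tfrac1{2\pi}\log(L/R)-C,\qquad
\langle\mu_j,\mu_j\rangle\le\tfrac1{2\pi}\log(L/\eta)+C.$$
Their total contribution is at least $-CR\log R$.

Inserting these estimates and \eqref{field} in Lemma \ref{ins}, we arrive at
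$$0\le2t\int_\Omega\langle T,\nabla v\rangle\,dA+C(t^2R^2+R)\log R.$$
The choices $t=\pm R^{-1/2}$ prove the lemma.
\end{proof}

\subsection{Averaging over the circles}

\begin{lem}\label{shear}
If $a$ is a function of order $0$ supported in $\{R<\rho<5R\}$, then
$$\Big|\int a\,T(\nabla\rho,\nabla^\perp\rho)\,dA\Big|\le CR^{3/2}\log R.$$
\end{lem}

\begin{proof}
Take $\omega=Ra$, and let $I_r$ be the integral in Lemma \ref{slip}. Put
$$f=\int_\rho^{5R}\omega\cdot(\rho-r)\,dr=-\tfrac12\,\omega\cdot(5R-\rho)^2.$$
Differentiating twice under the integral sign gives
$$\nabla^2f=\int_\rho^{5R}\nabla^2\big(\omega\cdot(\rho-r)\big)\,dr
-\omega\,\nabla\rho\otimes\nabla\rho.$$
Rotation by a right angle commutes with covariant differentiation, so Fubini's
theorem yields
$$\int_R^{5R}I_r\,dr=\int\langle T,\nabla\nabla^\perp f\rangle\,dA
+R\int a\,T(\nabla\rho,\nabla^\perp\rho)\,dA.$$
The left-hand side is $O(R^{5/2}\log R)$ by Lemma \ref{slip}. The field
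$R^{-1}\nabla^\perp f$ has order $1$ and is divergence free, so the first term on
the right is $O(R^2)$ by Lemma \ref{wl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt4}]
Choose $q_1,q_2$ at distance $3R$ from $p$, in directions which differ by $\pi/4$,
and put $\rho_i=d(\cdot,q_i)$. On $D(p,R/10)$ the angle between $\nabla\rho_1$ and
$\nabla\rho_2$ stays between $\pi/8$ and $3\pi/8$. The symmetrizations of
$\nabla\rho_i\otimes\nabla^\perp\rho_i$, $i=1,2$, therefore form a uniformly
nondegenerate frame for the trace-free symmetric tensors there.

Expand the trace-free symmetric part of $\nabla v$ in this frame. The coefficients
$a_1,a_2$ have order $0$ and are supported in $D(p,R/10)$. Since $T$ is symmetric
and trace-free,
$$\langle T,\nabla v\rangle=\sum_{i=1}^2a_i\,T(\nabla\rho_i,\nabla^\perp\rho_i).$$
The theorem now follows from Lemmas \ref{wl} and \ref{shear}.
\end{proof}

\section{The potential of a Fekete set}\label{pot}

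Fix a smooth function $\phi\ge0$ on $[0,\infty)$, supported in $[0,1]$ and with
integral $1$. Put
$$\phi_r(x,y)=\frac1{\pi r^2}\,\phi\Big(\frac{|x-y|^2}{r^2}\Big),\qquad
A_rf(x)=\int\phi_r(x,y)f(y)\,dA(y),$$
and define $A_r$ similarly on measures. A cap of Euclidean radius $s$ has area
$\pi s^2$, so $A_r1=1$. The operators $A_r$ commute with rotations, with $\Delta$
and with $G$. Let $c_1=10^{-4}$.

\begin{lem}\label{dyad}
For a Fekete set and $1\le r\le c_1L$ we have, everywhere on $\Sigma$,
$$|A_r\nu|\le Cr^{-5/2}\log(2r),\qquad|A_rU-A_{2r}U|\le Cr^{-1/2}\log(2r).$$
\end{lem}

\begin{proof}
We apply Theorem \ref{mt4} with $R=30r$. For the first bound take
$v=r^4\nabla\phi_r(p,\cdot)$, for which $\int U\dv v\,dA=-r^4A_r\nu(p)$.

For the second, let $u=|\cdot-p|^2$, and write
$\phi_r(p,\cdot)-\phi_{2r}(p,\cdot)=\psi(u)$. We have
$|\nabla u|^2=4u(1-u/4L^2)$ and $\Delta u=4-2u/L^2$. Hence the field
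$$v=\frac{r^2\int_0^u\psi}{4u(1-u/4L^2)}\,\nabla u$$
satisfies $\dv v=r^2\psi(u)$. It has order $1$, and it vanishes for $u\ge4r^2$
because $\psi$ has integral zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt1}]
Put $r_k=2^{-k}c_1L$, and choose $k_0$ with $1\le r_{k_0}<2$. We have
$A_{r_0}U=G(A_{r_0}\nu)$ and $\int|G(x,\cdot)|\,dA\le Cr_0^2$. The first bound in
Lemma \ref{dyad} thus gives $|A_{r_0}U|\le Cr_0^{-1/2}\log(2r_0)$. Telescoping with
the second bound,
$$|A_{r_{k_0}}U|\le C\sum_{k=0}^{k_0}r_k^{-1/2}\log(2r_k)\le C.$$
By Lemma \ref{mic}, $A_{r_{k_0}}|\log d(\cdot,X)|\le C$ and
$|\tilde U-A_{r_{k_0}}\tilde U|\le C$. Hence $|\tilde U|\le C$, that is,
$e^{-2\pi U}\asymp d(\cdot,X)$ on $\Sigma$. Scaling back to $\Sp$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Letting $x\to x_j$ in Theorem \ref{mt1} gives the estimate for
$\prod_{k\ne j}|x_j-x_k|$. Since $\dist(x,X)\le C/\sqrt n$ on $\Sp$, the theorem
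also gives $P_X\le C$, while $\int P_X^2\,d\sigma\ge1$ by Jensen's inequality.
Inserting these bounds in \eqref{cond}, we obtain $\cond(X)\asymp\sqrt n$.
\end{proof}

\section{Positive temperature}\label{temp}

Now let $X\subset\Sigma$ have the law \eqref{gibbs}. Constants may depend on
$\beta$. Given the other points, $x_j$ has a density proportional to
$e^{-2\pi\beta U_j}$. Fubini's theorem therefore gives the insertion identity
\begin{equation}\label{exch}
\bfE\int\ell_j(y)^\beta f(x_j,y)\,dA(y)=\bfE\int f(y,x_j)\,dA(y),\qquad f\ge0.
\end{equation}
By rotation invariance, $X$ has intensity $dA$.

\subsection{Microscopic estimates}
Put
$$M(x)=1+\inf_{c\in\mathbb R}\int_{D(x,4)}|U-c|\,dA.$$
Testing $-\Delta U=\nu$ against a bump function shows that
\begin{equation}\label{count}
\#(X\cap D(x,3))\le CM(x).
\end{equation}

\begin{lem}\label{mom}
We have $\bfE M(x)^4\le C$.
\end{lem}

\begin{proof}
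Let $\xi(y)=(1+d(x,y))^{-3}$, so that $\int\xi\,dA\le C$. Define
$$\Theta=2+\sum_j\xi(x_j)\Big(1+\int\ell_j^\beta\,\xi\,dA\Big).$$
By \eqref{exch}, $\bfE\Theta\le C$. Since $\Delta\log\ell_j\ge-2\pi$, the sub-mean
value inequality and Jensen's inequality give
$\ell_j(y)^\beta\le C\int_{D(y,1)}\ell_j^\beta\,dA$. Hence
\begin{equation}\label{sup}
\ell_j(y)^\beta\le\frac{C\,\Theta}{\xi(x_j)\xi(y)}\qquad\text{for all $j$ and $y$}.
\end{equation}
Using this in \eqref{lagr}, we find
$$1\le C\Theta^{1/\beta}e^{-d(x,X)^2/4}\sum_j\xi(x_j)
\le C\Theta^{1+1/\beta}e^{-d(x,X)^2/4}.$$
So $r:=d(x,X)+4$ satisfies $r^2\le C\log\Theta$.

Let $x_j$ be a point nearest to $x$. Put $D=D(x_j,r)$ if $r\le L$, and $D=\Sigma$
otherwise. By \eqref{sup}, $w_j\ge-C\log\Theta$ on $D$. Also
$\int_Dw_j\,dA\le Cr^4$. In the first case this follows from Lemma \ref{basic}. In
the second, the integral equals $-nU_j(x_j)\le Cn^2$, since $G\ge-1/4\pi$. It
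follows that
$$\int_D|w_j|\,dA\le C\log^2\Theta.$$
Now $D(x,4)\subset D$, and $U-w_j$ differs from $G(\cdot,x_j)$ by a constant, where
$|\nabla G(\cdot,x_j)|\le C/d(\cdot,x_j)$. Thus $M(x)\le C\log^2\Theta$, which
proves the lemma.
\end{proof}

\subsection{Ward's identity in mean square}
Let $1\le R\le L$, and let $v$ be a smooth vector field supported in $D=D(p,R)$,
with $|v|\le CR$ and $|\nabla v|\le C$. Put
$$W_j=\dv v(x_j)-2\pi\beta\,v(x_j)\cdot\nabla U_j(x_j),\qquad W=\sum_jW_j,$$
and write $d_{jk}=d(x_j,x_k)$. Let
$$Y=\int_{D(p,R+3)}M^2\,dA.$$
By Lemma \ref{mom}, $\bfE Y^2\le CR^4$. By \eqref{count}, the number of pairs
$(j,k)$ with $x_j\in D$ and $d_{jk}\le5/2$, including $j=k$, is at most $CY$.

\begin{lem}\label{w2}
We have $\bfE W^2\le CR^4\log(2R)$.
\end{lem}

\begin{proof}
We integrate by parts in $x_j$. This is legitimate because the conditional density
vanishes like $d_{jk}^\beta$, and $d_{jk}^{\beta-1}$ has an integrable gradient.

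First, $2\pi\beta\,\bfE|\nabla U_j(x_j)|^2=\frac{n-1}n$. By rotation invariance,
it follows that $\sum_j\bfE W_j^2\le CR^4$. Next, for $j\ne k$,
$$\bfE W_jW_k=-\bfE\big[v(x_j)\cdot\nabla_{x_j}W_k\big]
\le CR^2\,\bfE\big[d_{jk}^{-2}\,\1_{\{x_j,x_k\in D\}}\big],$$
since the mixed second derivatives of $G$ are $O(d^{-2})$. By \eqref{count} and
Lemma \ref{mom}, the pairs with $d_{jk}>1$ contribute at most
$$CR^2\iint_{D(p,R+1)^2}\frac{\bfE[M(x)M(y)]}{(1+d(x,y))^2}\,dA(x)\,dA(y)
\le CR^4\log(2R).$$

For close pairs, condition on all points but $x_j$, and write the density of $x_j$
as $|y-x_k|^\beta f(y)$. Then $\Delta\log f\ge-C$, so $f(y)e^{C|y-x_k|^2}$ is
subharmonic in $D(x_k,3)$. Consequently the supremum of $f$ over $D(x_k,1)$ is at
most $C$ times its integral over $\{2\le d(\cdot,x_k)\le5/2\}$. As $d^{\beta-2}$ is
locally integrable, we infer that
$$\bfE\big[d_{jk}^{-2}\,\1_{\{x_k\in D,\ d_{jk}\le1\}}\big]
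\le C\,\bfP(x_k\in D,\ d_{jk}\le5/2).$$
These pairs therefore contribute at most $CR^2\,\bfE Y\le CR^4$.
\end{proof}

\begin{lem}\label{w3}
With $V=A_1U$, we have $W=-2\pi\beta\int v\cdot\nabla V\,dA+O(Y)$.
\end{lem}

\begin{proof}
Note that $|\nabla V|+|\Delta V|\le CM$ and $\sum_j\phi_1(\cdot,x_j)=1-\Delta V$.
Also $\sum_j\dv v(x_j)=O(Y)$.

Let $\tilde G(\cdot,y)=A_1A_1G(\cdot,y)$. This is a smooth function, radial about
$y$, and $\sum_k\tilde G(\cdot,x_k)=A_1V$. The difference $G-\tilde G$ is a function
$\psi$ of the distance $d$, with $|\psi'(d)|\le C/d$, and $\psi'(d)=0$ for
$d\ge5/2$. Hence
$$\sum_jv(x_j)\cdot\nabla U_j(x_j)
=\sum_{j\ne k}\psi'(d_{jk})\,v(x_j)\cdot\nabla_{x_j}d_{jk}
+\sum_jv(x_j)\cdot\nabla A_1V(x_j).$$
In the first sum we combine the terms $(j,k)$ and $(k,j)$. Since
$$|v(x_j)\cdot\nabla_{x_j}d_{jk}+v(x_k)\cdot\nabla_{x_k}d_{jk}|
\le d_{jk}\sup|\nabla v|,$$
this sum is $O(Y)$.

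For $x_j\in D$, let $K_j$ be the smallest infinitesimal rotation with
$K_j(x_j)=v(x_j)$. Then $|\nabla K_j|\le CR/L$, so $|K_j-v|\le C$ on the support of
$\phi_1(x_j,\cdot)$. Since $A_1$ commutes with rotations, the second sum equals
$$\sum_{x_j\in D}A_1(K_j\cdot\nabla V)(x_j)
=\int(v\cdot\nabla V)(1-\Delta V)\,dA+O(Y).$$
Finally, if $T$ is the stress tensor of the present $V$, then
$-\int(v\cdot\nabla V)\Delta V\,dA=\int\langle T,\nabla v\rangle\,dA=O(Y)$.
\end{proof}

Take $v=r^4\nabla\phi_r(p,\cdot)$ and $R=2r$. Then
$\int v\cdot\nabla V\,dA=r^4A_rA_1\nu(p)$, and the last two lemmas give
\begin{equation}\label{hot}
\bfE\,(A_rA_1\nu(p))^2\le Cr^{-4}\log(2r),\qquad1\le r\le c_1L.
\end{equation}

\section{Quadrature and discrepancy}\label{quad}

We prove Theorems \ref{mt2} and \ref{mt3} together. For Fekete sets the symbol
$\bfE$ is to be ignored. Regard the $Y_{m,i}$ as functions on $\Sigma$, and put
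$$\hat X(m)=\sum_i\Big|\sum_jY_{m,i}(x_j)\Big|^2,\qquad
Q(r)=n^{-2}\sum_{1\le m\le L/r}\bfE\hat X(m).$$
By duality,
\begin{equation}\label{wce}
\wce_s(X)^2=n^{-2}\sum_{m\ge1}(1+m)^{-2s}\hat X(m).
\end{equation}

By the Funk--Hecke formula, $A_r$ acts on harmonics of degree $m$ as
multiplication by a number $a_r(m)$. This number is an average of the Legendre
polynomial $P_m(t)$ over $1-r^2/2L^2\le t\le1$. Since $|P_m'|\le m(m+1)/2$, we have
$a_r(m)\ge\frac12$ for $m\le L/r$. Parseval's formula gives
$$\frac1n\int(A_r\nu)^2\,dA=n^{-2}\sum_{m\ge1}a_r(m)^2\hat X(m),$$
and similarly for $A_rA_1\nu$, with multiplier $a_r(m)a_1(m)$.

If $r\le1$, the left-hand side is at most $Cn^{-1}r^{-2}$ times the number of pairs
$(j,k)$ with $d(x_j,x_k)\le5/2$. The expectation of this number is $O(n)$, by
Lemma \ref{mic}, or by \eqref{count} and Lemma \ref{mom}. For $r\ge1$ we use
Lemma \ref{dyad} or \eqref{hot}. Altogether,
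$$Q(r)\le C\cdot\begin{cases}
r^{-2},&0<r\le1,\\
r^{-5}\log^2(2r),&1\le r\le c_1L,\ \text{for Fekete sets},\\
r^{-4}\log(2r),&1\le r\le c_1L,\ \text{for the Coulomb gas}.
\end{cases}$$

Now split the sum \eqref{wce} at the points $m=L/r_k$, where $r_k=2^{-k}c_1L$ and
$k\ge0$. This gives
$$\bfE\wce_s(X)^2\le C_sL^{-2s}\sum_{k\ge0}r_k^{2s}\,Q(r_k).$$
The terms with $r_k\le1$ have a bounded sum because $s>1$. The other terms have a
bounded sum if $s<5/2$ for Fekete sets, and if $s<2$ for the Coulomb gas. Since
$L^2\asymp n$, the assertions about $\wce_s$ follow.

For caps, the Funk--Hecke formula gives
$$\mathcal V(X,\theta)=\sum_{m\ge1}\gamma_m(\theta)^2\hat X(m),\qquad
\gamma_m(\theta)=\frac12\int_{\cos\theta}^1P_m(t)\,dt
=\frac{\sin^2\theta\;P_m'(\cos\theta)}{2m(m+1)}.$$
The classical estimate $|P_m'(\cos\theta)|\le Cm^{1/2}(\sin\theta)^{-3/2}$, see
\cite[Section 7.33]{Sz}, shows that $\gamma_m(\theta)^2\le Cm^{-3}\sin\theta$.
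Hence
$$\bfE\,\mathcal V(X,\theta)\le Cn^2\sin\theta\;\bfE\wce_{3/2}(X)^2
\le C\sqrt n\,\sin\theta.$$

For Fekete sets, integration over $\theta$ gives $D_2(X)\le Cn^{-3/4}$, and the
opposite inequality is Beck's theorem \cite{Be}. For the Coulomb gas, rotation
invariance shows that $\bfE\,\mathcal V(X,\theta)$ is the variance of the number of
points in any cap of radius $\theta$. Theorems \ref{mt2} and \ref{mt3} are proved.
\qed

\end{document}
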